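\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\X}{\mathcal X}\newcommand{\Y}{\mathcal Y}\newcommand{\ZZ}{\mathcal Z}
\newcommand{\OO}{\mathcal O}\newcommand{\M}{\mathcal M}\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}\newcommand{\K}{\mathcal K}\newcommand{\N}{\mathcal N}
\newcommand{\J}{\mathcal J}\newcommand{\F}{\mathcal F}\newcommand{\LL}{\mathcal L}
\newcommand{\p}{\mathfrak p}\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\T}{\mathbf T}\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}
\newcommand{\one}{\mathbf 1}\newcommand{\Ho}{H_{\mathrm{ord}}}
\newcommand{\pr}{\mathrm{pr}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Hom}{Hom}
\numberwithin{equation}{section}
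\newtheorem{mainthm}{Theorem}\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}\newtheorem{defn}[prop]{Definition}

\title[Unramifiedness in weight one]{Torsion in the Coherent Cohomology of Hilbert Modular Varieties and Unramifiedness in Weight One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a totally real field and $p$ an odd prime unramified in $F$. We prove that the Galois representations attached to non-Eisenstein torsion classes in the coherent cohomology of Hilbert modular varieties, in every degree, are unramified at each prime $\p\mid p$ where the weight is one. This was conjectured by Calegari--Geraghty and Emerton--Reduzzi--Xiao. The proof constructs congruences between ordinary torsion classes and ordinary cusp forms which respect the operator $U_\p$. It does not require $p$ to split in $F$.
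\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation: Weight 1 Torsion Classes}

A weight one eigenform mod $p$ need not lift to characteristic $0$. It still has a Galois representation, and this representation is unramified at $p$ \cite{Ed,Wi,CG}. On Shimura varieties of higher dimension, the analogous torsion classes occur in several degrees of coherent cohomology. Galois representations were attached to them by Emerton--Reduzzi--Xiao \cite{ERX1} in the Hilbert case, and by Boxer \cite{Box} and Goldring--Koskivirta \cite{GK} in much greater generality. These authors use generalized Hasse invariants to produce congruences with holomorphic forms of large weight. The congruences respect the Hecke operators away from $p$, and do not determine the Galois representation at $p$.

Calegari and Geraghty \cite{CG} conjectured that these representations satisfy local-global compatibility at $p$, and their modularity lifting method needs this in every degree. For Hilbert modular varieties in weight one the prediction is unramifiedness. Emerton, Reduzzi and Xiao \cite[Introduction]{ERX2} conjecture that some power of the ideal defining the unramified locus of the local deformation ring kills the non-Eisenstein cohomology in parallel weight one. They also expect unramifiedness at $\p\mid p$ as soon as the weights above $\p$ are one. We prove both statements for odd $p$ unramified in $F$, and show that no power of the ideal is needed.

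\subsection{Galois Representations and Congruences}

Let $F$ be totally real of degree $d>1$, let $p$ be an odd prime unramified in $F$, and fix $\p\mid p$ of norm $q=p^f$. Let $R$ be the ring of integers of a large unramified extension of $\Q_p$. Let $\Sigma$ be the set of embeddings $\OO_F\to R$, and $\Sigma_\p$ the subset inducing $\p$. Let $\X/R$ be the Hilbert modular variety of a sufficiently small level prime to $p$. A weight $\kappa=((k_\tau)_{\tau\in\Sigma},w)$ with all $k_\tau\equiv w \pmod 2$ gives a line bundle $\omega^\kappa$ on $\X$.

Let $\T=R[T_v,S_v]$ be the Hecke algebra at the primes $v$ not dividing $p$ or the level. We fix a non-Eisenstein maximal ideal $\m\subset\T$. This means that there is an absolutely irreducible $\bar\rho:G_F\to\GL_2(\T/\m)$ such that $\bar\rho(\Frob_v)$ has characteristic polynomial $x^2-T_vx+S_v$. We write $H^i(-)$ for cuspidal coherent cohomology localized at $\m$. On $\X$ this agrees with the localized cohomology of the canonical extension to a toroidal compactification.

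\begin{mainthm}\label{A}
Suppose that $w=1$ and $k_\tau=1$ for all $\tau\in\Sigma_\p$. Let $r\ge1$, and let $\T_r$ be the image of $\T_\m$ in the endomorphisms of $\bigoplus_iH^i(\omega^\kappa/p^r)$. Then the representation $\rho:G_F\to\GL_2(\T_r)$ attached to these Hecke operators is unramified at $\p$. The characteristic polynomial of $\rho(\Frob_\p)$ is $x^2-T_\p x+S_\p$.
\end{mainthm}

Here $T_\p$ is the operator of \cite{Di1}. The condition $w=1$ is a normalization, since changing $w$ twists $\rho$ by a power of the cyclotomic character. It corresponds to $w=-1$ in the conventions of \cite{ERX2}. The theorem for coefficients in $R$, or in a ramified extension, follows by taking limits and direct sums.

We deduce Theorem \ref{A} from a congruence theorem valid in all weights. Let $\pi_1:\Y\to\X$ be the integral model with Iwahori level at $\p$, and let $\K$ be the relative dualizing sheaf of $\pi_1$. Put
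\[
\nu_\tau(\kappa)=\tfrac12\bigl(w-1-|k_\tau-1|\bigr),\qquad \nu(\kappa)=\textstyle\sum_{\tau\in\Sigma_\p}\nu_\tau(\kappa).
\]
The integer $\nu_\tau(\kappa)$ is the smaller expected Hodge--Tate weight at $\tau$. We will define an integral operator $U$ on $H^i(\K\otimes\omega^\kappa)$ and on $H^i(\K\otimes\omega^\kappa/p^r)$. It is $p^{-\nu(\kappa)}U_\p$ on the generic fiber. We write $\Ho^i$ for the largest summand on which $U$ is invertible.

\begin{mainthm}\label{B}
For all $\kappa$, $i$ and $r$, the $\T[U]$-module $\Ho^i(\K\otimes\omega^\kappa/p^r)$ is a subquotient of a finite sum $\bigoplus_j\Lambda_j/p^r$. Here $\Lambda_j$ is a $\T[U]$-stable lattice in a space of $U$-ordinary cusp forms with Iwahori level at $\p$. Its weight $\kappa_j=((k_{j,\tau}),w)$ satisfies $|k_{j,\tau}-1|\ge2$ for all $\tau$, and
\[
\nu_\tau(\kappa_j)\equiv\nu_\tau(\kappa)\pmod{(q-1)p^{r-1}}\qquad(\tau\in\Sigma_\p).
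\]
\end{mainthm}

It follows that the Galois representations attached to ordinary torsion classes are ordinary at $\p$ (Corollary \ref{ordinary}). The proof also gives a vanishing theorem with no lower bound on the weights.

\begin{mainthm}\label{C}
Suppose that $p$ is inert in $F$. Then $\Ho^i(\K\otimes\omega^\kappa/p^r)=0$ unless
\[
\#\{\tau:k_\tau<1\}\le i\le\#\{\tau:k_\tau\le1\}.
\]
If no $k_\tau$ equals $1$, then $\Ho^*(\K\otimes\omega^\kappa)$ is $R$-free and concentrated in one degree.
\end{mainthm}

The closest earlier results are the following.
\begin{itemize}
\item In degree $0$, unramifiedness is proved in various forms by Dimitrov--Wiese \cite{DW}, Emerton--Reduzzi--Xiao \cite{ERX2}, Deo--Dimitrov--Wiese \cite{DDW}, De Maria \cite{DM} and Kansal--Levin--Savitt \cite{KLS}. Degree $d$ is related to degree $0$ by Serre duality.
\item For the intermediate degrees, \cite{ERX2} treats a real quadratic field with $p>3$ inert, when $\bar\rho(\Frob_p)$ has distinct eigenvalues and the image of $\bar\rho$ contains $\mathrm{SL}_2(\mathbf F_p)$. We know of no earlier unconditional result in these degrees for $d>2$.
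\item Grossi \cite{Gr}, following Boxer--Pilloni \cite{BP1}, develops higher Hida theory for Hilbert modular varieties when $p$ is totally split. Theorem \ref{C} is an analog of her vanishing results for inert $p$. The degrees which appear match the Cousin complexes of the rational theory \cite{BP2}.
\end{itemize}
We do not treat $p=2$, ramified $p$, or Eisenstein $\m$. In degree $0$ some of the papers above do.

\subsection{Constructing Congruences at Iwahori Level}

Consider first a modular curve. The special fiber of $X_0(p)$ has two components. Filtering the weight one sheaf by them gives a complex $H^0(\omega^p)\to H^1(\omega^{2-p})$, both of whose terms lift to characteristic $0$. For our $\Y$ there are $2^f$ pieces $Y_S$, indexed by the subsets $S\subset\Sigma_\p$. All but two of them lie over the non-ordinary locus, and $\pi_1$ has fibers of positive dimension on them. The argument has four steps.
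\begin{enumerate}
\item We factor $U$ through a vector bundle on $\X$, built from functions on the group scheme $A[\p]$. This makes $U$ act on many integral structures on $\omega^\kappa$, and on line bundles $Q_S$ on the $Y_S$.
\item We show that the ordinary cohomology of $Q_S$ is unchanged by certain twists. A positivity argument then shows that it is concentrated in degree $|S|$.
\item Hence the cohomology mod $p^r$ of one integral structure is a subquotient of that of the next. After many such steps the $Y_S$ no longer interact, and we can shift the weight separately on each.
\item In weight one, the ordinary part contains two copies of the cohomology of $\X$. This forces inertia to act trivially.
\end{enumerate}
Step 4 is the doubling argument of Wiese and Calegari--Geraghty \cite{Wi,CG}. The filtration by the $Y_S$ is a form of the dicing of Diamond--Kassaei--Sasaki \cite{DKS}. The first half of step 3 is modeled on the d\'ecalage functor \cite[\S8]{BO}. At the primes above $p$ other than $\p$ we use Hasse invariants as in \cite{ERX1,Box}.

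\subsection{Overview and Advice for the Reader}

Section \ref{s2} recalls the geometry. Sections \ref{s3} and \ref{s4} carry out steps 1 and 2. Theorem \ref{B} is proved in Section \ref{s5}, and Theorem \ref{A} in Section \ref{s6}. The essential case is that of inert $p$. There the set $\Sigma'$ below is empty, and the only coefficient sheaves are $\omega^\kappa$ and $\omega^\kappa/p^r$.

\subsection{Notation and Conventions}

Put $\Sigma'=\Sigma\setminus\Sigma_\p$. Frobenius permutes $\Sigma$; we write $\tau^+$ for the image of $\tau$ and $\tau^-$ for its preimage. In $\Z^{\Sigma_\p}$ we have the basis vectors $e_\tau$, the indicator vectors $1_S$, and $\one=1_{\Sigma_\p}$. The special fibers of $\X,\Y$ are $X,Y$, and their reductions mod $p^r$ are $\X_r,\Y_r$. If $\M$ is a sheaf on $\Y$ and $\G$ one on $\X$, then $\M\otimes\G$ means $\M\otimes\pi_1^*\G$.

The element $\Frob_v$ is a geometric Frobenius, and it corresponds to a uniformizer under class field theory. The cyclotomic character has Hodge--Tate weight $-1$. The operator $T_v$ is $(\mathrm Nv)^{-1}$ times the trace of pullback along the universal $v$-isogeny. The operator $S_v$ is $(\mathrm Nv)^{-1}$ times pullback along $A\to A/A[v]$.

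\section{Hilbert Modular Varieties with Iwahori Level}\label{s2}

This section collects the geometric facts that we use. The references are \cite{Pa,GO,Di1,Di2}.

\subsection{The Integral Models}

The scheme $\X$ is the quotient of a moduli scheme of polarized abelian varieties $A$ with real multiplication, by a group which rescales the polarizations. Similarly $\Y$ parameterizes pairs $(A,H)$, where $H\subset A[\p]$ is an $\OO_F/\p$-vector space scheme of order $q$. Put $H^\flat=A[\p]/H$ and let $\psi:A\to A/H$ be the quotient map. Let $W$ be the automorphism $(A,H)\mapsto(A/H,H^\flat)$ of $\Y$, and put $\pi_2=\pi_1W$.

We make all constructions on the moduli schemes. They are functorial for prime to $p$ isogenies, hence Hecke equivariant. The sheaves whose cohomology we take descend to $\X$ or $\Y$. A single line bundle may only descend mod $p$ after taking a power, which is enough to define its numerical class.

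Let $\omega_\tau$ and $\delta_\tau$ be the $\tau$-parts of the Hodge bundle and of $\wedge^2H^1_{\mathrm{dR}}(A)$. Set
\[
\omega^\kappa=\bigotimes_\tau\omega_\tau^{k_\tau}\delta_\tau^{(w-k_\tau)/2},\qquad\N_\tau=\omega_\tau^2\delta_\tau^{-1}.
\]
On $\Y$ we write $\omega'_\tau,\delta'_\tau$ for the bundles attached to $A/H$. For $\tau\in\Sigma'$, the map $\psi^*$ identifies them with $\omega_\tau,\delta_\tau$. For $\tau\in\Sigma_\p$, the map $\psi^*:\delta'_\tau\to\delta_\tau$ is $p$ times an isomorphism, and there are maps
\[
a_\tau=\psi^*:\omega'_\tau\to\omega_\tau,\qquad b_\tau=p\,a_\tau^{-1}:\omega_\tau\to\omega'_\tau .
\]
They generate invertible ideals $\fa_\tau,\fb_\tau$ with $\fa_\tau\fb_\tau=(p)$ and $W^*\fa_\tau=\fb_\tau$. We regard $a_\tau$ as the section $1$ of $\fa_\tau^{-1}$, and $b_\tau$ as the section $p$ of $\fa_\tau$. For $n\in\Z^{\Sigma_\p}$ put $\fa^n=\prod\fa_\tau^{n_\tau}$, a fractional ideal.

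By the theory of local models, the torsor over $\Y$ which trivializes the $\fa_\tau$ maps smoothly to
\begin{equation}\label{local}
\operatorname{Spec}\textstyle\bigotimes_{\tau\in\Sigma_\p}R[a_\tau,b_\tau]/(a_\tau b_\tau-p).
\end{equation}
We use two theorems of Diamond \cite[Theorems A and C]{Di1}.
\begin{itemize}
\item As a fractional ideal $\K=q^{-1}\fa^{\one}$, and the duality trace $\pi_{1*}\K\to\OO_\X$ is the usual trace on the generic fiber.
\item The complexes $R\pi_{1*}\OO_\Y$ and $R\pi_{1*}\K$ are vector bundles in degree $0$.
\end{itemize}
The formulas for $\psi^*$ show that
\begin{equation}\label{theta}
\theta_\kappa=q^{-1}p^{-\nu(\kappa)}\psi^*:\pi_2^*\omega^\kappa\to\K\otimes\omega^\kappa
\end{equation}
is an isomorphism times $\prod_{k_\tau>1}a_\tau^{k_\tau-1}\prod_{k_\tau<1}b_\tau^{1-k_\tau}$, the products being over $\tau\in\Sigma_\p$.

\subsection{Strata and Coefficient Sheaves}

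For $S\subset\Sigma_\p$, let $Y_S\subset Y$ be the smooth subscheme defined by $b_\tau=0$ for $\tau\in S$ and $a_\tau=0$ for $\tau\notin S$. For $\tau\in\Sigma_\p$, let $D_\tau\subset Y_S$ be the divisor $a_\tau=b_\tau=0$. For $\tau\in\Sigma'$, let $D_\tau$ be the divisor, on $X$ or $Y_S$, of the partial Hasse invariant $h_\tau$. The $D_\tau$ have simple normal crossings on $Y_S$, by \eqref{local}, \cite{GO} and the Serre--Tate theorem. Put
\[
Z_{S,T}=Y_S\cap\bigcap_{\tau\in T}D_\tau\quad(T\subset\Sigma),\qquad X_I=\bigcap_{\tau\in I}D_\tau\subset X\quad(I\subset\Sigma').
\]
If $T\ne\emptyset$ or $S\notin\{\emptyset,\Sigma_\p\}$, then $Z_{S,T}$ contains no ordinary point and is proper. The maps $\pi_1:Y_\emptyset\to X$ and $\pi_2:Y_{\Sigma_\p}\to X$ are isomorphisms, which identify $\sum_{\tau\in\Sigma}D_\tau$ with the divisor of the total Hasse invariant.

For $\tau\in\Sigma'$, the square $h_\tau^2$ is a section of $\N_{\tau^-}^p\N_\tau^{-1}$, and $\N_{\tau^-}^p\N_\tau$ has a canonical trivialization on $D_\tau$ \cite[\S3]{ERX1}. Both are compatible with $\psi^*$, since $\psi$ is an isomorphism on the $p$-divisible groups away from $\p$. A large $p$-power of a section of a line bundle lifts canonically to any given nilpotent thickening on which $p$ is nilpotent \cite[Lemma 7.1.2]{Box}. Fix $r$, and let $\tilde h_\tau$ be the canonical lift of $h_\tau^{2p^{r-1}}$ to $\X_r$. Then $\prod_{\tau\in\Sigma'}\tilde h_\tau$ is a section of
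\[
\N=\bigotimes_{\tau\in\Sigma'}\N_\tau^{(p-1)p^{r-1}}.
\]

\begin{defn}
A \emph{coefficient sheaf of weight $\kappa$} is $\omega^\kappa$, or a finite direct sum of sheaves $\omega^\kappa\otimes\mathcal I_1/\mathcal I_2$, where $\mathcal I_2\subset\mathcal I_1\subset\OO_{\X_r}$ are ideals generated by monomials in the $\tilde h_\tau$. It is equipped with the map $\theta:\pi_2^*\G\to\K\otimes\G$ induced by $\theta_\kappa$.
\end{defn}

The $h_\tau$ form a regular sequence on $X$, on $Y$ and on each $Y_S$. So a torsion coefficient sheaf $\G$ is flat over $R/p^r$, and $\G/p$ is an iterated extension of automorphic line bundles on the $X_I$. Moreover $\G$ is Tor-independent of $\Y$ over $\X$, and $\G/p$ is Tor-independent of $Y_S$ over $X$. For $I\subset\Sigma'$ and $t\ge1$ put
\[
\J_{I,t}=\N^t\otimes\OO_{\X_r}/(\tilde h_\tau^t:\tau\in I).
\]
The Koszul complex of the $\tilde h_\tau^t$ is a resolution by coefficient sheaves
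\begin{equation}\label{koszul}
0\to\omega^\kappa/p^r\to\G^0\to\G^1\to\cdots,\qquad\G^j=\bigoplus_{|I|=j}\omega^\kappa\otimes\J_{I,t}.
\end{equation}

\subsection{The Boundary}

Near each cusp, every sheaf $\M$ whose cohomology we take is a sum of sheaves $p^a\LL/p^b\LL$, with $\LL$ an automorphic line bundle and $0\le a\le b\le\infty$. Let $\M^!$ be the sheaf on the minimal compactification of sections whose Fourier expansions have no constant term. It is the direct image of the subcanonical extension, whose higher direct images vanish; see \cite[\S3.3]{Box}, and note that the boundary charts of $\Y$ have the same shape as those of $\X$ \cite{Di2}. So $\M\mapsto\M^!$ preserves the exact sequences below. By definition $H^i(\M)$ is the cohomology of $\M^!$ localized at $\m$. The maps $W$ and $\pi_1$ extend to the minimal compactifications.

\begin{lem}\label{cusps}
Restriction from $\X^{\min}$ to $\X$ induces equivalences on the mapping spaces between the complexes $R\pi_{1*}\M^!$. The same holds if we include the sheaves $\M^!$ on $\X^{\min}$. Thus any morphism or diagram of such complexes on $\X$ induces one on cuspidal cohomology.
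\end{lem}

\begin{proof}
Let $V\subset\X^{\min}$ be the complement of the non-ordinary locus of $X$. It contains the cusps, and $\pi_1$ is finite over it. So our complexes are sheaves on $V$. By Mayer--Vietoris for the cover by $\X$ and $V$, it suffices to show that any map $\pi_{1*}\M\to\pi_{1*}\M'$ over $V\cap\X$ preserves cuspidal sections.

On a boundary chart with lattice of exponents $\Lambda$, these sheaves are sums of modules of Fourier series with exponents in $\Lambda$ or $\p^{-1}\Lambda$. A linear map is therefore a finite matrix of Fourier series, indexed by cosets of $\Lambda$. The exponents in each entry are permuted by a group of units of finite index, and the poles have finite order. By Koecher's argument these exponents are totally positive or zero. Multiplication by such series preserves the series with totally positive exponents.
\end{proof}

\begin{lem}\label{eis}
For an automorphic line bundle $\LL$ on $X$, the cohomology groups of its canonical and subcanonical extensions agree after localizing at $\m$.
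\end{lem}

\begin{proof}
We recall the standard argument. The cohomology of $\LL$ on the toroidal boundary is a sum, over the cusps, of the cohomology of a group of units acting on the line of constant terms. Let $v$ have a totally positive generator congruent to $1$ modulo $p$ and the level. The Hecke correspondence at $v$ has two branches over each cusp, of degrees $1$ and $\mathrm Nv\equiv1$. Each returns to the same cusp and induces the identity on this cohomology. So $T_v$ acts as $2$ and $S_v$ as $1$. If $\m$ were in the support, $\bar\rho$ would be unipotent, and hence trivial, on the Galois group of a ray class field. This contradicts absolute irreducibility.
\end{proof}

\section{The Operator $U$ and Raynaud Group Schemes}\label{s3}

In this section we define $U$ on a family of lattices and on their graded pieces, and we compare the graded pieces.

\subsection{Factorized Sheaves}

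\begin{defn}
A \emph{factorized sheaf} is a coherent sheaf $\M$ on $\Y$, together with a vector bundle $E$ on $\X$ or on $X$ and maps
\[
W^*\M\xrightarrow{\ \alpha\ }\pi_1^*E\xrightarrow{\ \beta\ }\M .
\]
We call $E$ its \emph{middle term}.
\end{defn}

Given a coefficient sheaf $\G$, consider the composite
\begin{equation}\label{defU}
R\pi_{1*}W^*(\M\otimes\G)\xrightarrow{\alpha\otimes\theta}R\pi_{1*}\K\otimes E\otimes\G\xrightarrow{\Tr}E\otimes\G\xrightarrow{\beta}R\pi_{1*}(\M\otimes\G).
\end{equation}
By Lemma \ref{cusps} it induces a map on cuspidal cohomology. Precomposing with $W^*$ defines an operator $U$ on $H^i(\M\otimes\G)$, which commutes with $\T$.

The construction is natural in $(\M,E)$ and in $\G$. It applies to complexes, and it commutes with connecting maps for sequences that are exact on both $\M\otimes\G$ and $E\otimes\G$. In particular $U$ does not change if we replace $E$ by $E'$ along a map $E\to E'$ compatible with $\alpha$ and $\beta$. All the groups $H^i$ are finite $R$-modules, so taking ordinary parts is exact.

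\subsection{Functions on $A[\p]$}

For $\tau\in\Sigma_\p$, take the part of the augmentation ideal of $A[\p]$, $H$ and $H^\flat$ on which $(\OO_F/\p)^\times$ acts by the Teichm\"uller lift of $\tau$. We get a vector bundle $\E_\tau$ on $\X$ and line bundles $L_\tau$ and $L_\tau^\flat=W^*L_\tau$ on $\Y$. Inflation and restriction of functions give
\[
L^\flat_\tau\xrightarrow{\alpha}\pi_1^*\E_\tau\xrightarrow{\beta}L_\tau .
\]

By Raynaud's classification \cite[\S1.4]{Ra}, the algebra $\OO_H$ is generated by the $L_\tau$, and the $\tau$-part of the cotangent space $\omega_H$ is the cokernel of the multiplication map $L_{\tau^-}^p\to L_\tau$. This cotangent space is also the cokernel of $a_\tau$. Comparing Fitting ideals, and arguing in the same way for $H^\flat$, we see that multiplication gives isomorphisms
\begin{equation}\label{ray}
L_{\tau^-}^p\cong\fa_\tau L_\tau,\qquad(L^\flat_{\tau^-})^p\cong\fb_\tau L^\flat_\tau .
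\end{equation}

Let $\E_\tau^+\subset\E_\tau$ be the part lying in the square of the augmentation ideal. It is the kernel of the surjection $\E_\tau\to\omega_{A[\p],\tau}=\omega_\tau/p$, so it is a vector bundle containing $p\E_\tau$. As $\alpha$ and $\beta$ come from algebra maps, they restrict to
\[
\fb_\tau L_\tau^\flat\to\pi_1^*\E_\tau^+\to\fa_\tau L_\tau .
\]
Put $B_\tau=\E_\tau/\E_\tau^+$ and $C_\tau=\E_\tau^+/p\E_\tau$. These are vector bundles on $X$, and there are exact sequences
\begin{equation}\label{BC}
0\to C_\tau\to\E_\tau/p\to B_\tau\to0,\qquad0\to B_\tau\xrightarrow{p}\E_\tau^+/p\to C_\tau\to0.
\end{equation}

\begin{lem}\label{zero}
The map $\alpha\otimes\alpha:L_\tau^\flat\otimes\fb_\tau L_\tau^\flat\to\pi_1^*(B_\tau\otimes C_\tau)$ is zero.
\end{lem}

\begin{proof}
The composite $\omega_{H^\flat}\to\omega_{A[\p]}\to\omega_H$ is zero, so the first factor lands in $\fa_\tau\pi_1^*B_\tau$. The second lands in $\fb_\tau\pi_1^*(\E_\tau/p)\cap\pi_1^*C_\tau$. This equals $\fb_\tau\pi_1^*C_\tau$, because $C_\tau$ is locally a direct summand of $\E_\tau/p$. Finally $\fa_\tau\fb_\tau=(p)$.
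\end{proof}

For $n\in\Z^{\Sigma_\p}$ define $N(n)_\tau=pn_{\tau^+}-n_\tau$. By \eqref{ray} we have $\fa^n=\bigotimes L_\tau^{N(n)_\tau}$. Call $n$ \emph{positive} if every $N(n)_\tau\ge1$. This forces every $n_\tau\ge1$, as one sees by taking $n_{\tau^+}$ minimal. For positive $n$, the sheaf $\fa^n$ is factorized, with middle term $\E^{N(n)}=\bigotimes\E_\tau^{\otimes N(n)_\tau}$.

On the generic fiber, the map $H\to A[\p]/H'$ is zero if $H=H'$, and is otherwise an isomorphism compatible with \eqref{ray}. So for every positive $n$ the generic fiber of \eqref{defU} is given by
\begin{equation}\label{generic}
(U\phi)(A,H)=\sum_{H'\ne H}\theta_\kappa\,\phi(A/H',A[\p]/H').
\end{equation}
This is $p^{-\nu(\kappa)}U_\p$. The vector $n=\one$ is positive, and $\fa^\one=q\K$. This defines the operator $U$ of Theorem \ref{B}.

\subsection{Lattices}

Fix a positive $n$ and put $N=N(n)$. For $J\subset\Sigma_\p$, the sheaf $\M_J=\fa^{n+1_J}$ is factorized with middle term
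\[
E_J=\bigotimes_{\tau\in J}\E_\tau^+\otimes\bigotimes_{\tau\notin J}\E_\tau\otimes\E^{N-\one}.
\]
If $n+1_J$ is positive, this gives the same $U$ as the middle term $\E^{N(n+1_J)}$, by the multiplication maps $\E_{\tau^-}^{\otimes p}\to\E_\tau^+$. Define
\[
Q_S(n)=\M_S\Big/\Bigl(\sum_{\tau\notin S}\M_{S\cup\tau}+\sum_{\tau\in S}p\M_{S\setminus\tau}\Bigr)=\fa^{n+1_S}|_{Y_S}.
\]
It is factorized. Its middle term is the same quotient of $E_S$, namely
\[
\bigotimes_{\tau\notin S}B_\tau\otimes\bigotimes_{\tau\in S}C_\tau\otimes\E^{N-\one}.
\]

A \emph{height function} is an integer valued function $\varphi$ on the subsets of $\Sigma_\p$ such that $\varphi(J)-\varphi(J\cup\tau)\in\{0,1\}$ for all $J$ and $\tau$. Put
\[
\M(\varphi)=\sum_Jp^{\varphi(J)}\M_J,\qquad E(\varphi)=\sum_Jp^{\varphi(J)}E_J.
\]
For example $\M(0)=\fa^n$, and the function $J\mapsto f-|J|$ gives $\fa^{n+\one}$.

\begin{lem}\label{lattices}
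The pair $(\M(\varphi),E(\varphi))$ is a factorized sheaf. If $\varphi\le\varphi'$, there is a chain of such pairs from $\M(\varphi')$ to $\M(\varphi)$ whose successive quotients are the factorized sheaves $Q_S(n)$, with $S$ occurring $\varphi'(S)-\varphi(S)$ times.
\end{lem}

\begin{proof}
Locally on $\X$ we have $\E_\tau=\E^1\oplus\E^0$ with $\E_\tau^+=\E^1\oplus p\E^0$. Likewise $R[a,b]/(ab-p)$ is the $R$-module $aR[a]\oplus R[b]$, and its ideal $(a)$ is $aR[a]\oplus pR[b]$. Taking tensor products, we find local decompositions
\[
E_J=\bigoplus_Sp^{|J\setminus S|}E^S,
\]
and similarly for $\M_J$ on the model \eqref{local}. Since $\min_J(\varphi(J)+|J\setminus S|)=\varphi(S)$, we get $E(\varphi)=\bigoplus p^{\varphi(S)}E^S$, and likewise for $\M(\varphi)$. So $E(\varphi)$ is a vector bundle. Moreover, if $\varphi'$ is obtained from $\varphi$ by raising the value at $S$ by one, then multiplication by $p^{\varphi(S)}$ identifies $Q_S(n)$ and its middle term with the two quotients.

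In general, among the $S$ with $\varphi(S)<\varphi'(S)$, choose one minimizing $2\varphi(S)+|S|$. By minimality, $\varphi(S\cup\tau)=\varphi(S)$ for $\tau\notin S$, and $\varphi(S\setminus\tau)=\varphi(S)+1$ for $\tau\in S$. So raising the value at $S$ by one gives a height function, and we conclude by induction.
\end{proof}

\subsection{Independence of the Lattice}

\begin{prop}\label{indep}
For each $S$ and each coefficient sheaf $\G$, the $\T[U]$-module $\Ho^i(Q_S(n)\otimes\G)$ is independent of the positive vector $n$.
\end{prop}

\begin{proof}
If $n_\tau$ is a smallest coordinate of $n$, then $N(n)_\tau\ge p-1\ge2$, and $n+e_\tau$ is again positive. Repeating this step connects $n$ to $M\one$ for all large $M$. So it suffices to compare $n$ and $n+e_\tau$ when $N(n)_\tau\ge2$. We can then take the two middle terms to be
\[
P\otimes\E_\tau\otimes E'\quad\text{and}\quad P\otimes\E^+_\tau\otimes E'.
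\]
Here $P=B_\tau$ if $\tau\notin S$, $P=C_\tau$ if $\tau\in S$, and $E'$ is the product of the other factors.

Suppose $\tau\notin S$. Multiplication by $p$ gives a morphism $\gamma:Q_S(n)\to Q_S(n+e_\tau)$. On the second factor of the middle terms it is the composite $\E_\tau/p\twoheadrightarrow B_\tau\hookrightarrow\E_\tau^+/p$ from \eqref{BC}. By Lemma \ref{zero}, the map $\alpha$ for $n+e_\tau$ lands in the subbundle $B_\tau\otimes B_\tau\otimes E'$. Since $a_\tau=0$ on $Y_S$, the map $\beta$ for $n$ factors through the quotient $B_\tau\otimes B_\tau\otimes E'$. Using these two maps in \eqref{defU}, we obtain
\[
V:H^i(Q_S(n+e_\tau)\otimes\G)\to H^i(Q_S(n)\otimes\G),\qquad V\gamma=U,\quad\gamma V=U.
\]
So $\gamma$ is an isomorphism on ordinary parts.

Suppose $\tau\in S$. The inclusion of lattices gives $\gamma:Q_S(n+e_\tau)\to Q_S(n)$, which on the second factor is $\E_\tau^+/p\twoheadrightarrow C_\tau\hookrightarrow\E_\tau/p$. By Lemma \ref{zero}, the map $\alpha$ for $n$ lands in $C_\tau\otimes C_\tau\otimes E'$. Since $b_\tau=0$ on $Y_S$, the map $\beta$ for $n+e_\tau$ factors through $C_\tau\otimes C_\tau\otimes E'$. We conclude as before.
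\end{proof}

\section{Vanishing on the Components}\label{s4}

We now show that the ordinary cohomology of $Q_S(n)$ is concentrated in degree $|S|$. By Proposition \ref{indep} we may take $n$ large, so that asymptotic vanishing theorems apply.

\subsection{Ample Divisors on the Strata}

Fix $S$. Put $s_\tau=-1$ for $\tau\in S$, and $s_\tau=1$ for the other $\tau\in\Sigma$. Let $\lambda_\tau$ be the rational numerical class of $L_\tau$ for $\tau\in\Sigma_\p$, and of $\omega_\tau$ for $\tau\in\Sigma'$. Then
\begin{equation}\label{classes}
D_\tau=s_\tau(p\lambda_{\tau^-}-\lambda_\tau)\ \text{ on }Y_S,\qquad\lambda_\tau+p\lambda_{\tau^-}=0\ \text{ on }D_\tau .
\end{equation}
For $\tau\in\Sigma'$ this was recalled above. For $\tau\in\Sigma_\p$, \eqref{ray} gives $[\omega'_\tau]-[\omega_\tau]=[\fa_\tau]=p\lambda_{\tau^-}-\lambda_\tau$, and hence the first formula. Since $[\fb_\tau]=-[\fa_\tau]$, it also gives $[L_\tau^\flat]=-\lambda_\tau$. Now $\omega_\tau\cong L_\tau$ where $a_\tau=0$, and $\omega'_\tau\cong L_\tau^\flat$ where $b_\tau=0$. This proves the second formula. It also shows that all $[\omega_\tau]$ and $[\omega'_\tau]$ lie in the span of the $\lambda$'s on $Y_S$.

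\begin{lem}\label{ample}
Suppose that $Z_{S,T}$ is proper. Let $u\in[-1,1]^\Sigma$ with $u_\tau=1$ for $\tau\notin T$. Then $\xi=\sum u_\tau D_\tau$ is ample on $Z_{S,T}$.
\end{lem}

\begin{proof}
For $T'\supset T$ we look for a formal identity in the $\lambda_\tau$ of the shape
\begin{equation}\label{identity}
\sum_{\tau\in\Sigma}u_\tau s_\tau(p\lambda_{\tau^-}-\lambda_\tau)+\sum_{\tau\in T'}y_\tau(\lambda_\tau+p\lambda_{\tau^-})=\sum_{\tau\notin T'}x_\tau s_\tau(p\lambda_{\tau^-}-\lambda_\tau).
\end{equation}
Put $z_\tau=s_\tau(u_\tau-x_\tau)$ for $\tau\notin T'$, and $z_\tau=s_\tau u_\tau+y_\tau$ for $\tau\in T'$. Comparing coefficients gives
\[
pz_{\tau^+}=z_\tau\quad(\tau\notin T'),\qquad pz_{\tau^+}=2s_\tau u_\tau-z_\tau\quad(\tau\in T').
\]
This system is a contraction, so it has a unique solution, and $|z_\tau|\le2/(p-1)\le1$. If $|z_\tau|=1$, then $\tau^-\in T'$ and $|z_{\tau^-}|=1$. Going round the Frobenius orbit, we get $\tau\in T'$. So $x_\tau=1-s_\tau z_\tau>0$ for all $\tau\notin T'$.

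Thus on $Z_{S,T'}$ the class $\xi$ is a strictly positive combination of the $D_\tau$ with $\tau\notin T'$. The same contraction shows that every class in the span of the $\lambda_\tau$ is some combination of these $D_\tau$.

Let $\eta=\sum_{\tau\in\Sigma}([\omega_\tau]+[\omega'_\tau])$. It lies in this span. It is ample on $Z_{S,T}$, because $(\pi_1,\pi_2)$ is quasi-finite and $\bigotimes\omega_\tau$ is ample on $X^{\min}$. For small $\epsilon>0$, the class $\xi-\epsilon\eta$ still has positive coefficients on every $Z_{S,T'}$. Given a curve in $Z_{S,T}$, take $T'$ maximal such that $Z_{S,T'}$ contains it. We see that $\xi-\epsilon\eta$ has nonnegative degree on the curve. So $\xi-\epsilon\eta$ is nef, and $\xi$ is ample.
\end{proof}

\begin{lem}\label{asymptotic}
Let $\F$ be a line bundle on $Z_{S,I}$, assumed automorphic if $Z_{S,I}$ is not proper. For all large $t$ and all $u\in\Z^\Sigma$ with $|u_\tau|\le t$, the cuspidal cohomology of $\F(\sum u_\tau D_\tau)$ vanishes in degrees $i>\#\{\tau\notin I:u_\tau<t\}$.
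\end{lem}

\begin{proof}
We prove this simultaneously on all $Z_{S,T}$ with $T\supset I$, with $T$ in place of $I$ in the bound.

First suppose that $u_\tau=t$ for all $\tau\notin T$. If $Z_{S,T}$ is proper, then by Lemma \ref{ample} the classes $t^{-1}\sum u_\tau D_\tau$ lie in a compact set of ample classes. Fujita's vanishing theorem \cite{Fu} then kills the higher cohomology for large $t$, uniformly in $u$. Otherwise $Z_{S,T}\cong X$, and we are twisting by a power of the line bundle of the total Hasse invariant. Then Serre vanishing on the minimal compactification applies.

In general, choose $\tau\notin T$ with $u_\tau<t$. Write $\F_u$ for the twisted sheaf, and use
\[
0\to\F_u\to\F_{u+e_\tau}\to\F_{u+e_\tau}|_{Z_{S,T\cup\tau}}\to0.
\]
The bound for the middle term is at most the bound for $\F_u$, and the bound for the last term is one less. Induct on $\sum_{\tau\notin T}(t-u_\tau)$.
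\end{proof}

\subsection{The Vanishing Theorem}

\begin{prop}\label{vanish}
Let $n$ be positive, and let $\G$ be a torsion coefficient sheaf.
\begin{enumerate}
\item $\Ho^i(Q_S(n)\otimes\G)=0$ for $i<|S|$.
\item For all large $t$, $\Ho^i(Q_S(n)\otimes\G\otimes\N^t)=0$ for $i>|S|$.
\item For fixed $\kappa$, all large $t$ and all $I\subset\Sigma'$, $\Ho^i(Q_S(n)\otimes\omega^\kappa\otimes\J_{I,t})=0$ for $i>|S|$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{indep} we may take $n=M\one$, with any $M\ge1$. We then prove that the whole of $H^i$ vanishes. On $Y_S$ we have
\[
Q_S(M\one)=\OO\Bigl(M\sum_{\tau\in\Sigma_\p}s_\tau D_\tau-\sum_{\tau\in S}D_\tau\Bigr).
\]

For (2) and (3), take $M=2p^{r-1}t$, so that $\N^t=\OO(M\sum_{\tau\in\Sigma'}D_\tau)$ mod $p$. In both cases the sheaf is an iterated extension of line bundles $\F(\sum u_\tau D_\tau)$ on strata $Z_{S,I}$ with $I\subset\Sigma'$. Here $\F$ lies in a finite set independent of $t$, all $|u_\tau|\le M$, and $u_\tau=M$ for $\tau\notin S\cup I$. Apply Lemma \ref{asymptotic}.

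For (1), it suffices to treat $\F(M\sum_{\tau\in\Sigma_\p}s_\tau D_\tau)$ on $Z=Z_{S,I}$, for fixed $\F$ and large $M$. Its Serre dual is a fixed line bundle twisted by $\sum u_\tau D_\tau$, where $u_\tau$ is $M$ on $S$, $-M$ on $\Sigma_\p\setminus S$, and $0$ on $\Sigma'$. By Lemma \ref{asymptotic}, the dual has no cohomology in degrees above $\dim Z-|S|$. If $Z$ is proper, this proves (1). Otherwise $Z\cong X$, and duality gives the vanishing for the canonical extension. Then use Lemma \ref{eis}.
\end{proof}

Say that $S$ is \emph{compatible} with $\kappa$ if $k_\tau\le1$ for $\tau\in S$ and $k_\tau\ge1$ for $\tau\in\Sigma_\p\setminus S$.

\begin{cor}\label{compatible}
Let $\G$ be a torsion coefficient sheaf of weight $\kappa$, and let $n$ be positive. If $\Ho^i(Q_S(n)\otimes\G)=0$ for every $S$ compatible with $\kappa$, then $\Ho^i(\fa^n\otimes\G)=0$.
\end{cor}

\begin{proof}
Filter $\fa^n\otimes\G$ by powers of $p$, and apply Lemma \ref{lattices} to the constant functions $0$ and $1$. The graded pieces are the $Q_S(n)\otimes\G$. The sheaf $W^*Q_S(n)$ is a line bundle on $Y_{\Sigma_\p\setminus S}$. If $S$ is not compatible with $\kappa$, then $\theta_\kappa$ vanishes there by \eqref{theta}, so $U=0$ on that piece.
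\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Here $\N$ is trivial, so $\Ho^i(Q_S(\one)\otimes\omega^\kappa)=0$ for $i\ne|S|$. The first assertion follows from Corollary \ref{compatible}. For the second, a perfect complex over $R$ whose reduction mod $p$ has cohomology in one degree is a free module in that degree.
\end{proof}

\section{Construction of Congruences}\label{s5}

In this section we prove Theorem \ref{B}. We keep $\kappa$ and $r$ fixed.

\subsection{Changing the Lattice}

\begin{prop}\label{decalage}
Let $(\G^\bullet,\partial)$ be a bounded complex of torsion coefficient sheaves. Suppose that $\Ho^i(Q_S(n)\otimes\G^j)=0$ for all $S$, all $j$ and all $i\ne|S|$. Then for positive $n$ and any $i$,
\[
\Ho^i\bigl(\fa^n\otimes(\G^\bullet,\partial)\bigr)\quad\text{is a $\T[U]$-subquotient of}\quad\Ho^i\bigl(\fa^{n+\one}\otimes(\G^\bullet,p\partial)\bigr).
\]
\end{prop}

\begin{proof}
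Define height functions $\varphi'_j(J)=i-j-|J|$ and $\varphi_j=\max(0,\varphi'_j)$. They decrease as $j$ increases. So we obtain complexes and maps
\[
\fa^n\otimes\G^\bullet\longleftarrow\M(\varphi_\bullet)\otimes\G^\bullet\longrightarrow\M(\varphi'_\bullet)\otimes\G^\bullet .
\]
Since $\M(\varphi'_j)=p^{i-j-f}\fa^{n+\one}$, the complex on the right is isomorphic to $\fa^{n+\one}\otimes(\G^\bullet,p\partial)$.

Consider one step of a chain from Lemma \ref{lattices}, with quotient $Q_S(n)$. As $\G^j$ is flat over $R/p^r$, tensoring this step with $\G^j$ gives a map whose kernel and cokernel are both $Q_S(n)\otimes\G^j$. The same holds for the middle terms. So the cone of this map has ordinary cohomology only in degrees $|S|-1$ and $|S|$.

The functions $\varphi_j$ and $0$ differ only at sets with $|S|\le i-j-1$. So the cone of the left arrow has ordinary cohomology only in degrees at most $i-1$, and this arrow is surjective on $\Ho^i$. The functions $\varphi_j$ and $\varphi'_j$ differ only at sets with $|S|\ge i-j+1$. So the cone of the right arrow has ordinary cohomology only in degrees at least $i$, and this arrow is injective on $\Ho^i$.
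\end{proof}

\subsection{Changing the Weight}

For $S\subset\Sigma_\p$, let $s=s^S\in\{\pm1\}^{\Sigma_\p}$ be the vector of signs used above. Put
\[
\N_S=\bigotimes_{\tau\in\Sigma_\p}\N_\tau^{s_\tau},\qquad\mu_S=\prod_{\tau\in S}a_\tau\prod_{\tau\in\Sigma_\p\setminus S}b_\tau\in H^0(\Y,\fa^s).
\]
Let $Y_S^\circ\subset Y$ be the locus where $\mu_S\ne0$. It is the open part of $Y_S$ which meets no other $Y_{S'}$.

\begin{prop}\label{shift}
For each $S$ compatible with $\kappa$ there are integers $\ell,m>0$, with $(q-1)p^{r-1}\mid m$, and a Hecke invariant section $g_S$ of $\fa^{\ell s}\otimes\N_S^m$ on $\Y_r$, with the following property. Let $\kappa_S$ be the weight of $\omega^\kappa\otimes\N_S^m$. For all large $M$ and all $I,t,i$, multiplication by the $g_S$ is a $\T[U]$-equivariant injection
\[
\Ho^i(\fa^{M\one}\otimes\omega^\kappa\otimes\J_{I,t})\hookrightarrow\bigoplus_S\Ho^i(\fa^{M\one+\ell s}\otimes\omega^{\kappa_S}\otimes\J_{I,t}).
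\]
\end{prop}

\begin{proof}
\emph{Kernels.} Let $\ZZ$ be the derived fiber product of two copies of $\pi_1:\Y_r\to\X_r$. Its points are triples $(A,H,H')$, with projections $\pr_1$ to $(A,H)$ and $\pr_2$ to $(A,H')$. It has finitely many nonzero homotopy sheaves, because $\X$ is regular. For line bundles $P,P'$ on $\Y_r$, the K\"unneth formula and duality give
\[
H^0\bigl(\ZZ,\pr_1^*P\otimes\pr_2^*(\K\otimes W^*P'^{-1})\bigr)=\Hom(R\pi_{1*}W^*P',R\pi_{1*}P).
\]
We call such a section a \emph{kernel}. By Lemma \ref{cusps} and the identification $\pi_2^*\J_{I,t}=\pi_1^*\J_{I,t}$, it induces a map from the cuspidal cohomology of $P'\otimes\J_{I,t}$ to that of $P\otimes\J_{I,t}$. Composing this map with multiplication by a section $g$ multiplies the kernel by $\pr_1^*g$ if $g$ acts on the target, and by $\pr_2^*W^*g$ if it acts on the source.

Let $c_\tau=\pr_1^*\beta\circ\pr_2^*\alpha:\pr_2^*L_\tau^\flat\to\pr_1^*L_\tau$. The kernel of $U$ on $\fa^n\otimes\omega^\kappa$ is $c^{N(n)}\pr_2^*\theta_\kappa$, where $c^N=\prod c_\tau^{N_\tau}$. Increasing $n$ by $\one$ multiplies it by $c^{(p-1)\one}$. Let $\ZZ^\circ$ be the open subscheme where all $c_\tau\ne0$. After multiplication by a large power of $c^{(p-1)\one}$, a kernel on $\ZZ^\circ$ extends to $\ZZ$, and an identity of kernels on $\ZZ^\circ$ holds on $\ZZ$. Since $M$ may be taken large, it suffices to work on $\ZZ^\circ$.

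At a point of $\ZZ^\circ$ the map $H\to A[\p]/H'$ is an isomorphism, so $A[\p]=H\times H'$ and $H^\flat\cong H'$. The line $\omega_\tau$ is then $\omega_{H,\tau}\oplus\omega_{H',\tau}$. Hence exactly one of $a_\tau,b_\tau$ vanishes at $(A,H)$, and the other one vanishes at $(A,H')$. So $\ZZ^\circ$ is a disjoint union of open subschemes $\ZZ_S^\circ$, on which both $\pr_1$ and $W\pr_2$ land in $Y_S^\circ$.

\emph{The sections $g_S$.} The composite of the multiplication $L_{\tau^-}^p\to L_\tau$ and the comultiplication $L_\tau\to L_{\tau^-}^p$ is $p$ times a universal unit \cite[\S1.4]{Ra}. So up to this unit the two maps are $a_\tau$ and $b_\tau$, and on $Y_S^\circ$ one of them is invertible for each $\tau$. Going round the Frobenius orbit gives a generator of $L_\tau^{q-1}$ on $Y^\circ_S$. In the same way we get a generator of $(L^\flat_\tau)^{q-1}$. These generators, and $\mu_S$, are preserved by isomorphisms of the group schemes.

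On $Y_S^\circ$ the maps on cotangent spaces give isomorphisms $\omega_\tau\to L_\tau$ for $\tau\notin S$, and $L_\tau^\flat\to\omega_\tau$ for $\tau\in S$. So $\omega_\tau^{q-1}$ has a canonical generator. The polarization trivializes $\delta_\tau$ up to $\tau(\OO_{F,\p}^\times)$, and in these trivializations $\psi^*/p$ also lies in $\tau(\OO_{F,\p}^\times)$. So $\delta_\tau^{q-1}$ has a canonical generator mod $p$, which $\psi^*/p$ preserves. Together these give a generator $\varepsilon_S$ of $\N_S^{q-1}$ on $Y_S^\circ$.

Lift $\varepsilon_S^{p^{r-1}}$ canonically to the corresponding open subscheme of $\Y_r$. After multiplication by a large power $\mu_S^\ell$ it extends to a section $g_S$ on $\Y_r$. The $\mu_S$-power torsion of $\OO_{\Y_r}$ is killed by a power of $\mu_S$ which is independent of the prime to $p$ level. So after increasing $\ell$, the section $g_S$ is Hecke invariant. We also take it to be divisible by $\mu_S^r$, so that it vanishes on the open subschemes of $\Y_r$ given by the $Y_{S'}^\circ$ with $S'\ne S$.

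\emph{Equivariance.} Let $\vartheta_S=q\psi^*:\pi_2^*\N_S\to\pi_1^*\N_S$. Up to the isomorphisms $\psi^*/p$ on the $\delta_\tau$, it is $\prod_{\tau\notin S}a_\tau^2\prod_{\tau\in S}b_\tau^2$. Since $S$ is compatible with $\kappa$, we have $\theta_{\kappa_S}=\theta_\kappa\otimes\vartheta_S^m$. The identity $g_SU=Ug_S$ on $\ZZ^\circ$ therefore follows from
\begin{equation}\label{match}
\pr_1^*g_S=c^{\ell N(s)}\cdot\pr_2^*\vartheta_S^m\cdot\pr_2^*W^*g_S\qquad\text{on }\ZZ_S^\circ .
\end{equation}
On the other parts of $\ZZ^\circ$ both kernels are zero.

We first check \eqref{match} at a geometric point. Put $A''=A/H'$ and $H''=A[\p]/H'$, so that the image of the point under $W\pr_2$ is $(A'',H'')$. The isogeny $\psi':A\to A''$ maps $H$ isomorphically onto $H''$, and this isomorphism defines the $c_\tau$. Hence $c^{N(s)}$ matches the two values of $\mu_S$, and $\psi'^*$ matches the generators of $\omega_\tau^{q-1}$ for $\tau\notin S$. For $\tau\in S$, the map $b_\tau$ is induced by $p\psi'^{-1}$, which maps $A''[\p]/H''$ isomorphically onto $A[\p]/H$. So it too matches the generators. This proves \eqref{match} at geometric points.

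The ratio of the two sides of \eqref{match} is thus $1+x$, where $x\in H^0(\ZZ_S^\circ,\OO)$ vanishes at every point. Such an $x$ is nilpotent, as there are only finitely many homotopy sheaves. Also $p^r=0$. So $(1+x)^{p^e}=1$ for large $e$. Replacing $g_S$ by $g_S^{p^e}$, and multiplying $\ell$ and $m$ by $p^e$, we obtain \eqref{match}.

\emph{Injectivity.} If $S$ is compatible with $\kappa$, the kernel of $U$ on $\ZZ_S^\circ$ is divisible by the invertible section $\pr_2^*W^*g_S$. If $S$ is not compatible, it is divisible by $p$, by \eqref{theta}. So for large $M$ there are kernels $V_S$ and $V'$ with
\[
U=\sum_{S\text{ compatible}}V_S\,g_S+pV'.
\]
This identity holds on cohomology before localizing at $\m$. An ordinary class killed by $p$ and by all the $g_S$ is therefore killed by $U$, so it is zero. Hence the kernel of $(g_S)$ on the ordinary part has no $p$-torsion. As it is killed by $p^r$, it is zero.
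\end{proof}

\subsection{Completing the Proof}

\begin{proof}[Proof of Theorem \ref{B}]
First choose the weights $\kappa_S$ as in Proposition \ref{shift}. The only subset compatible with $\kappa_S$ is $S$, and $\nu_\tau(\kappa_S)=\nu_\tau(\kappa)-m$ for $\tau\in\Sigma_\p$. Next choose $t$ so that Proposition \ref{vanish}(3) holds for $\kappa$ and for all the $\kappa_S$.

The resolution \eqref{koszul} satisfies the hypothesis of Proposition \ref{decalage}. Apply that proposition $M-1$ times, with $M>r$. The differential becomes $p^{M-1}\partial=0$. So $\Ho^i(\K\otimes\omega^\kappa/p^r)$ is a subquotient of
\[
\bigoplus_{I\subset\Sigma'}\Ho^{i-|I|}(\fa^{M\one}\otimes\omega^\kappa\otimes\J_{I,t}).
\]
Take $M$ large and apply Proposition \ref{shift}. We are reduced to the modules
\[
\Ho^j(\fa^n\otimes\G),\qquad\G=\omega^{\kappa_S}\otimes\J_{I,t},\qquad n=M\one+\ell s,
\]
where $n$ is positive. By Proposition \ref{vanish} and Corollary \ref{compatible}, they vanish unless $j=|S|$.

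It remains to lift from the support of $\J_{I,t}$. Consider the part of \eqref{identity} indexed by $\Sigma'$, with all $u_\tau=1$ and $T'\cap\Sigma'=I$. Replace each $\lambda_\tau$ by $\N_\tau$ and clear denominators. This shows that a power of $\N$ has a section on $X_I$ which is a product of positive powers of the $h_\tau^2$ for $\tau\notin I$, and of powers of the trivializations of $\N_{\tau^-}^p\N_\tau$ for $\tau\in I$. Now take powers and lift canonically. For arbitrarily large $t'$ we get a section of $\N^{t'}$ on the support of $\J_{I,t}$. It is Hecke invariant, compatible with $\psi^*$, and equal to a trivialization times a monomial in the $\tilde h_\tau$ with $\tau\notin I$.

Multiplication by this section embeds $\G$ in $\G\otimes\N^{t'}$, and the cokernel is a coefficient sheaf. Let $\kappa'$ be the weight of $\omega^{\kappa_S}\otimes\N^{t+t'}$. Then $\G\otimes\N^{t'}$ is also a quotient of $\omega^{\kappa'}/p^r$, and the kernel is the twist of a fixed coefficient sheaf by $\N^{t'}$. For large $t'$ we obtain
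\[
\Ho^{|S|}(\fa^n\otimes\G)\hookrightarrow\Ho^{|S|}(\fa^n\otimes\G\otimes\N^{t'})\twoheadleftarrow\Ho^{|S|}(\fa^n\otimes\omega^{\kappa'}/p^r).
\]
The first map is injective by Proposition \ref{vanish}(1), and the second is surjective by Proposition \ref{vanish}(2). In both cases we use Corollary \ref{compatible}.

For large $t'$, the same results show that $\Ho^*(\fa^n\otimes\omega^{\kappa'}/p^r)$ is concentrated in degree $|S|$. Hence $\Lambda=\Ho^{|S|}(\fa^n\otimes\omega^{\kappa'})$ is $R$-free, and the last module above is $\Lambda/p^r$. By \eqref{generic}, $\Lambda[1/p]$ is the ordinary non-Eisenstein part of the coherent cohomology of the generic fiber in weight $\kappa'$. By \cite{Ha} it is a sum of spaces of invariants in cuspidal automorphic representations, whose archimedean components are the discrete series of weights $|k'_\tau-1|+1$. The conditions on $\kappa'$ hold by construction.
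\end{proof}

\section{Galois Representations}\label{s6}

\subsection{Ordinary Classes}

Let $G_\p\subset G_F$ be a decomposition group, with inertia subgroup $I_\p$. Let $\T^{\mathrm{ord}}$ be the image of $\T_\m$ in the endomorphisms of $\bigoplus_i\Ho^i(\K\otimes\omega^\kappa/p^r)$. Define a character $\chi$ of $G_\p$, with values in $\T^{\mathrm{ord}}[U]^\times$, through class field theory:
\begin{equation}\label{chi}
\chi(p^jx)=U^j\prod_{\tau\in\Sigma_\p}\tau(x)^{-\nu_\tau(\kappa)}\qquad(j\in\Z,\ x\in\OO_{F,\p}^\times).
\end{equation}

\begin{cor}\label{ordinary}
There is a representation $\rho:G_F\to\GL_2(\T^{\mathrm{ord}})$ such that $\rho(\Frob_v)$ has characteristic polynomial $x^2-T_vx+S_v$ at all good primes $v$. Put $\chi'=\chi^{-1}\det\rho|_{G_\p}$. Then $\tr\rho|_{G_\p}=\chi+\chi'$, and
\begin{equation}\label{ordid}
(\rho(g)-\chi(g))(\rho(g')-\chi'(g'))=0\qquad\text{for all }g,g'\in G_\p .
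\end{equation}
\end{cor}

\begin{proof}
Take the lattices $\Lambda_j$ of Theorem \ref{B}, for all $i$. Since $|k_{j,\tau}-1|\ge2$, a representation which is Steinberg at $\p$ is not ordinary. An unramified one has at most one unit eigenvalue of $U$. So $\T[U]$ acts semisimply on each $\Lambda_j[1/p]$.

By local-global compatibility in regular weight \cite{Sk}, the Galois representation of each eigenform is crystalline at $\p$. Its smaller Hodge--Tate weights are the $\nu_\tau(\kappa_j)$, and $p^{\nu(\kappa_j)}U$ is an eigenvalue of the $f$-th power of crystalline Frobenius. As $U$ is a unit, weak admissibility gives a $G_\p$-stable line, on which $G_\p$ acts by \eqref{chi} with $\kappa_j$ in place of $\kappa$. So both identities hold for each eigenform, with this character.

Let $\widetilde\T$ be the image of $\T_\m$ in the endomorphisms of $\bigoplus\Lambda_j$. By Chebotarev and Carayol's theorem \cite{Ca}, these Galois representations come from a single representation over $\widetilde\T$. The congruence on the $\nu_\tau(\kappa_j)$ shows that the characters agree with \eqref{chi} mod $p^r$. So the identities hold on $\bigoplus\Lambda_j/p^r$, and hence on every $\T[U]$-subquotient.
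\end{proof}

\subsection{Doubling}

Now let $\kappa$ be as in Theorem \ref{A}. Then $\nu_\tau(\kappa)=0$ for $\tau\in\Sigma_\p$, and $\theta_\kappa=q^{-1}\psi^*$ is an isomorphism. Put
\[
\mathcal H=\bigoplus_iH^i(\omega^\kappa/p^r),\qquad\mathcal H_0=\bigoplus_iH^i(\K\otimes\omega^\kappa/p^r).
\]
There are $\T$-linear maps $\iota,\iota':\mathcal H\to\mathcal H_0$. The first is $\pi_1^*$ followed by $\OO_\Y\subset\K$, and the second is $\theta_\kappa\pi_2^*$. The operator $T_\p$ of \cite{Di1} is $\Tr\circ\iota'$. The operator $S_\p$ is $q^{-1}$ times pullback along $A\to A/A[\p]$, and it is an automorphism of $\mathcal H$.

\begin{lem}\label{doubling}
We have $U\iota=\iota T_\p-\iota'$ and $U\iota'=\iota S_\p$. The map $(\iota,\iota'):\mathcal H\oplus\mathcal H\to\mathcal H_0$ is injective, and its image is $U$-stable and ordinary.
\end{lem}

\begin{proof}
Using $\theta_\kappa$ and $W^*\K\otimes\K=q^{-1}\OO_\Y$, the morphism \eqref{defU} over $R$ becomes
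\[
R\pi_{1*}(q^{-1}\OO_\Y)\otimes\omega^\kappa\to R\pi_{1*}\K\otimes\omega^\kappa .
\]
By Diamond's theorem this is a map of vector bundles, so it is determined by its generic fiber. By \eqref{generic} it is $\phi\mapsto\Tr\phi-\phi$. Restricting it to $\pi_{1*}\K\otimes\omega^\kappa$ gives the first relation. It multiplies functions pulled back from $\X$ by $q$, which gives the second. These are identities of maps of vector bundles, so they persist mod $p^r$ and on cohomology in every degree.

The relations show that $U$ acts bijectively on the image. Since $\Tr\circ\iota=q+1$, the composite of $(\iota,\iota')$ with $(\Tr,\Tr\circ U)$ is the matrix
\[
\begin{pmatrix}q+1&T_\p\\ qT_\p&(q+1)S_\p\end{pmatrix}.
\]
Mod $p$ it is triangular with invertible diagonal, so it is invertible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Lemma \ref{doubling}, $\T_r$ is a quotient of $\T^{\mathrm{ord}}$. So Corollary \ref{ordinary} gives $\rho:G_F\to\GL_2(\T_r)$, and its identities hold on $\iota\mathcal H\oplus\iota'\mathcal H$. The character $\chi$ is unramified, and $\chi(\phi)=U$ for any lift $\phi\in G_\p$ of $\Frob_\p$.

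Suppose that $t_0,t_1\in\T_r$ and that $t_0+t_1U$ kills $\iota'\mathcal H$. Then $\iota'(t_0y)+\iota(t_1S_\p y)=0$ for all $y\in\mathcal H$. By Lemma \ref{doubling}, $t_0=t_1=0$.

Now take $g\in I_\p$ and $g'=\phi$ in \eqref{ordid}. Since $\chi'(\phi)=\tr\rho(\phi)-U$, we get
\[
(\rho(g)-1)\bigl(\rho(\phi)-\tr\rho(\phi)\bigr)+(\rho(g)-1)\,U=0.
\]
Applying the previous paragraph to each matrix entry gives $\rho(g)=1$. So $\rho$ is unramified at $\p$.

Finally, $U^2-\tr\rho(\phi)\,U+\det\rho(\phi)=0$. Apply this to $\iota'y$. Lemma \ref{doubling} gives
\[
\iota\bigl((T_\p-\tr\rho(\phi))S_\p y\bigr)+\iota'\bigl((\det\rho(\phi)-S_\p)y\bigr)=0 .
\]
Hence $\tr\rho(\Frob_\p)=T_\p$ and $\det\rho(\Frob_\p)=S_\p$.
\end{proof}

\begin{thebibliography}{ERX2}
\bibitem[BO]{BO} P. Berthelot and A. Ogus, \emph{Notes on crystalline cohomology}, Princeton Univ. Press, 1978.
\bibitem[Box]{Box} G. Boxer, \emph{Torsion in the coherent cohomology of Shimura varieties and Galois representations}, thesis, Harvard University, 2015.
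\bibitem[BP1]{BP1} G. Boxer and V. Pilloni, \emph{Higher Hida and Coleman theories on the modular curve}, arXiv:2002.06845.
\bibitem[BP2]{BP2} G. Boxer and V. Pilloni, \emph{Higher Coleman theory}, arXiv:2110.10251.
\bibitem[CG]{CG} F. Calegari and D. Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).
\bibitem[Ca]{Ca} H. Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. 165 (1994).
\bibitem[DM]{DM} M. De Maria, \emph{Hilbert modular forms modulo $p$ of partial weight one and unramifiedness of Galois representations}, thesis, Lille and Luxembourg, 2020.
\bibitem[DDW]{DDW} S. Deo, M. Dimitrov and G. Wiese, \emph{Unramifiedness of weight 1 Hilbert Hecke algebras}, Algebra Number Theory 18 (2024).
\bibitem[Di1]{Di1} F. Diamond, \emph{Kodaira--Spencer isomorphisms and degeneracy maps on Iwahori-level Hilbert modular varieties: the saving trace}, arXiv:2111.10160.
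\bibitem[Di2]{Di2} F. Diamond, \emph{Compactifications of Iwahori-level Hilbert modular varieties}, arXiv:2211.06922.
\bibitem[DKS]{DKS} F. Diamond, P. Kassaei and S. Sasaki, \emph{A mod $p$ Jacquet--Langlands relation and Serre filtration via the geometry of Hilbert modular varieties: splicing and dicing}, arXiv:2001.00530.
\bibitem[DW]{DW} M. Dimitrov and G. Wiese, \emph{Unramifiedness of Galois representations attached to weight one Hilbert modular eigenforms mod $p$}, arXiv:1508.07722.
\bibitem[Ed]{Ed} B. Edixhoven, \emph{The weight in Serre's conjectures on modular forms}, Invent. Math. 109 (1992).
\bibitem[ERX1]{ERX1} M. Emerton, D. Reduzzi and L. Xiao, \emph{Galois representations and torsion in the coherent cohomology of Hilbert modular varieties}, arXiv:1307.8003.
\bibitem[ERX2]{ERX2} M. Emerton, D. Reduzzi and L. Xiao, \emph{Unramifiedness of Galois representations arising from Hilbert modular surfaces}, arXiv:1410.6203.
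\bibitem[Fu]{Fu} T. Fujita, \emph{Vanishing theorems for semipositive line bundles}, Lecture Notes in Math. 1016 (1983).
\bibitem[GK]{GK} W. Goldring and J.-S. Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois representations}, Invent. Math. 217 (2019).
\bibitem[GO]{GO} E. Goren and F. Oort, \emph{Stratifications of Hilbert modular varieties}, J. Algebraic Geom. 9 (2000).
\bibitem[Gr]{Gr} G. Grossi, \emph{Higher Hida theory for Hilbert modular varieties in the totally split case}, arXiv:2106.05666.
\bibitem[Ha]{Ha} M. Harris, \emph{Automorphic forms of $\bar\partial$-cohomology type as coherent cohomology classes}, J. Differential Geom. 32 (1990).
\bibitem[KLS]{KLS} K. Kansal, B. Levin and D. Savitt, \emph{Towards mod $p$ local-global compatibility for partial weight one Hilbert modular forms}, arXiv:2612.24728.
\bibitem[Pa]{Pa} G. Pappas, \emph{Arithmetic models for Hilbert modular varieties}, Compositio Math. 98 (1995).
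\bibitem[Ra]{Ra} M. Raynaud, \emph{Sch\'emas en groupes de type $(p,\dots,p)$}, Bull. Soc. Math. France 102 (1974).
\bibitem[Sk]{Sk} C. Skinner, \emph{A note on the $p$-adic Galois representations attached to Hilbert modular forms}, Doc. Math. 14 (2009).
\bibitem[Wi]{Wi} G. Wiese, \emph{On Galois representations of weight one}, arXiv:1102.2302.
\end{thebibliography}

\end{document}
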